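\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\al}{\alpha}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\tg}{\tilde g}
\newcommand{\hr}{\hat\rho}
\newcommand{\hq}{\hat q}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Cusp singularity for water waves\\ in the Rayleigh--Taylor stable regime}
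\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct smooth periodic solutions of the 2D water wave equations, without forcing or surface tension, whose interface forms a cusp $y\sim|x|^{2/3}$ at a finite time $T$. At every earlier time the interface is a smooth graph and the strict Rayleigh--Taylor condition holds. The curvature grows like $(T-t)^{-2}$ and the velocity gradient like $(T-t)^{-1}$. Such solutions exist for irrotational flow over every smooth non-flat bottom, and in infinite depth for every nonzero constant vorticity.
\end{abstract}

\section{Introduction}

In the splash singularity of Castro, C\'ordoba, Fefferman, Gancedo and G\'omez-Serrano \cite{splash,annals}, two pieces of a water wave collide while each of them remains smooth. We prove that a smooth water wave can also break down at a single point of its surface, with no collision. A trough sharpens, its curvature becomes infinite, and it ends in a cusp. Until that moment the wave stays in the regime where the Cauchy problem is well posed.

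The fluid fills the region $B(x)<y<\eta(x,t)$, with $x\in\T=\R/2\pi\mathbb Z$. Its velocity $v=(v_1,v_2)$ and pressure $P$ satisfy
\begin{equation}\label{euler}
\left\{\begin{array}{ll}
v_t+v\cdot\nabla v=-\nabla P-(0,g),\quad \nabla\cdot v=0,\quad \pa_xv_2-\pa_yv_1=\omega&\text{in the fluid},\\[2pt]
\eta_t+v_1\eta_x=v_2,\quad P=0&\text{on }y=\eta,
\end{array}\right.
\end{equation}
where $g\ge0$ and $\omega$ are constants. We treat two settings together:
\begin{enumerate}
\item[(I)] \emph{Irrotational flow over a bottom.} Here $\omega=0$, $B\in C^\infty(\T)$ is any nonconstant function, and $v$ is tangent to $y=B(x)$.
\item[(II)] \emph{Deep water with constant vorticity.} Here $\omega\ne0$ is arbitrary, $B=-\infty$, and $v+(\omega y,0)\to0$ as $y\to-\infty$.
\end{enumerate}

The Rayleigh--Taylor condition asks that $\sigma\equiv-\pa_\nu P>0$ on the interface, where $\nu$ is the outer normal. Without it the problem is ill posed \cite{Ebin}. With it, local well-posedness was proved by Wu \cite{Wu} in deep water, by Lannes \cite{Lannes} and Alazard--Burq--Zuily \cite{ABZ} over a bottom, and by Ifrim--Tataru \cite{IT} for constant vorticity. Continuation criteria can be found in Christodoulou--Lindblad \cite{CL} and de Poyferr\'e \cite{dP}. Su \cite{Su} showed that point vortices can change the sign of $\sigma$ during the evolution.

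Concerning breakdown, Castro et al.\ proved that a graph can turn over \cite{turn} and that splash singularities occur \cite{splash,annals}; see Coutand--Shkoller \cite{CS} for three dimensions. C\'ordoba--Enciso--Grubic \cite{CEG} obtained singularities for interfaces that have corners from the start. The collapse of an enclosed cavity is studied by Chen--Walsh--Wheeler \cite{CWW} and Luo--Yang \cite{LY}. With surface tension, Carballeira et al.\ \cite{cap} found self-similar solutions, asymptotic to a wedge, that form a corner.

The closest earlier works are the exact solutions with unaccelerated interface of Karabut--Zhuravleva \cite{KZ} and Zubarev--Karabut \cite{ZK}, some of which form cusps. They are related to the parabolic flows of John \cite{John} and Longuet-Higgins \cite{LH76}. The leading-order shape of our singularity, a collapsing parabola, is of this kind. Those unaccelerated solutions, however, have $\sigma\equiv0$. Liu and Pego \cite{LP} review them and point out that it was unknown whether a local singularity can develop from smooth data in a well-posed problem. Theorem \ref{main} shows that it can, in both settings above.

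In our solutions $\sigma>0$ for all $t<T$, but $\sigma$ tends to zero at the tip as $t\to T$. Irrotational flow with a flat bottom or infinite depth is not covered; there the maximum principle forbids this type of singularity (Remark \ref{sharp}).

As in \cite{splash}, we start from the singular state and reverse time. Let $Z$ be the conformal parametrization of the interface. The linearized equations depend on the pressure through $a=\sigma/|Z_\al|$. If $a$ stays smooth and positive while $Z_\al$ acquires a zero, they stay regular up to the singular time. Smoothness of $a$ imposes infinitely many nonlocal conditions on the singular state, and the main task is to satisfy all of them. They can be met by applying a suitable pressure away from the cusp. We then produce the effect of this pressure, to infinite order in time, by placing short waves on the surface. The mechanism is the one behind Longuet-Higgins' theory of microseisms \cite{LH50}: short standing waves exert an oscillating mean pressure that is felt many wavelengths away.

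Section 2 writes the equations in conformal variables. Section 3 states the main theorem and reduces it to two results, one on formal power series solutions and one on exact solutions. Sections 4 and 5 prove the first, and Section 6 proves the second. Section 7 lists some open questions.

\section{The equations in the conformal domain}

Let $\cO$ be the space of smooth functions on $\T$ whose Fourier series contain only the modes $e^{-ij\al}$, $j\ge0$. They extend holomorphically to $\Im w<0$, and the value at $-i\infty$ is the mean. For real $h$, let $\Pi h\in\cO$ have real part $h$ and real mean, so that $\Im\Pi h_\al=-|D|h$. We parametrize the interface by
$$Z=X+iY=\al+x_0+i\Pi Y,\qquad R=1/Z_\al,$$
with $x_0$ a real constant. If $X$ is strictly increasing, then $\Re Z_w>0$ in the lower half-plane, and $Z$ maps it conformally onto the region under a graph.

In case (I), let $\cH_Zh$ be the holomorphic function between $Z^{-1}(\{y=B(x)\})$ and $\R$ that has real part $h$ on $\R$ and is real on the lower curve. We call this curve the bottom too. We allow $h=\Gamma\al+\text{periodic}$, with $\Pi(\Gamma\al)=\Gamma w$. In case (II) we put $\cH_Z=\Pi$ and $\Gamma=0$, and the bottom means $w=-i\infty$. Set
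$$G_Zh=-\Im\pa_\al\cH_Zh,\qquad S_Z=\cH_Z-\Pi .$$
We will use two properties of these operators.
\begin{enumerate}
\item[(H1)] For every $m$, the map $(Y,h)\mapsto S_Zh$ is smooth from $H^{-m}\times H^{-m}$ to $C^m(\T)$ near any given interface above the bottom, even if $Z_\al$ vanishes somewhere.

Indeed, $\Re S_Zh$ is harmonic, vanishes on $\R$, and has Neumann data on the bottom determined by $\Pi h$. The bottom lies in a compact part of the open lower half-cylinder, where $\Pi$ is smoothing. The claim follows by flattening the bottom and using elliptic regularity.

\item[(H2)] If $\delta$ is the derivative in a parameter on which $Z$ and $h$ depend, then the function $\delta(\cH_Zh)-(\delta Z/Z_w)\pa_w\cH_Zh$ is real on the bottom. This is because it is the derivative at a fixed physical point.
\end{enumerate}

The function $v_1+\omega y-iv_2$ is holomorphic. Let $V$ be its composition with $Z$, and put
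$$W=V-\omega Y,\qquad \tg=g-\omega\Re V .$$
We call $V$ \emph{admissible} if $VZ_\al=\Phi_\al$, where $\Phi=\cH_Z\psi$ for a real $\psi$ with $\psi-\Gamma\al$ periodic. Then $\Phi$ is the complex potential, and $\Gamma$ measures the mean current.

We use the following form of the equations; compare \cite{Wu,Dy,IT}:
\begin{align}
Z_t&=NZ_\al, & N&=\bar WR+is_1-b,\label{Zeq}\\
V_t&=NV_\al+i\omega V+RF_\al, & F&=-\cH_Zh,\qquad h=\tfrac12|V|^2+\tg Y+p+s_2 .\label{Veq}
\end{align}
The real function $b$ is determined by requiring that $N$ be holomorphic in the lower half-plane with $\Re N(-i\infty)=0$. We have inserted three real periodic source terms: a surface pressure $p$, and functions $s_1,s_2$ that will arise from averaging. For $p=s_1=s_2=0$ this is the system \eqref{euler}. The implication that we need is checked in Section 6.

Since $\Re F=-h$, there is a real function $A$ with
\begin{equation}\label{Adef}
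\bar WV_\al+F_\al-i\tg Z_\al=-iA-(p+s_2)_\al .
\end{equation}
The sources contribute $-G_Z(p+s_2)$ to $A$. Equation \eqref{Veq} becomes
\begin{equation}\label{Veq2}
V_t+bV_\al=is_1V_\al+i\omega V+i\tg-R\big(iA+(p+s_2)_\al\big).
\end{equation}
In the absence of sources we obtain
\begin{equation}\label{lagr}
(\pa_t+b\pa_\al)Z=\bar W,\qquad (\pa_t+b\pa_\al)W=ig-iAR,
\end{equation}
so that $A=\sigma|Z_\al|$.

\begin{defi}
A pair $\sD=(Z,V)$ is a \emph{cusp datum} if
\begin{enumerate}
\item $R=U-i\gamma\cot(\al/2)$, where $0<\gamma<1$, $U\in\cO$ has mean $1-\gamma$, and $\Re U>0$ on $\T$;
\item the curve $Z$ lies strictly above the bottom;
\item $V$ is smooth on $\T$ and admissible.
\end{enumerate}
\end{defi}

For a cusp datum $Z$ is smooth, $Z_\al$ vanishes only at $\al=0$, and
\begin{equation}\label{tip}
Z_\al=\frac{i\al}{2\gamma}+O(\al^2),\qquad X_\al=|Z_\al|^2\Re U .
\end{equation}
Thus the curve is a graph with one downward cusp per period. When we vary a cusp datum we keep $\gamma$, $\Gamma$ and the mean of $Z-\al$ fixed, and we use the $C^\infty$ topology on $(U,V)$.

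\begin{rem}\label{jets}
By (H1), $\cH_Z\Re(ce^{-ij\al})=ce^{-ij\al}+O(j^{-\infty})$ as $j\to\infty$. This has two consequences.

First, no nontrivial real linear relation holds among the first three derivatives of $\cH_Z\psi$ at $0$ for all periodic $\psi$. Hence these derivatives can be prescribed. In particular, on a cusp curve there is a smooth admissible field with $\Gamma=0$ and any given value of $V_\al(0)$.

Second, suppose that $V$ is smooth and $VZ_\al-\pa_\al\cH_Z\psi$ is small. Add to $\psi$ a small combination of $\cos j\al$ and $\sin j\al$, for a fixed large $j$, so that $\pa_\al\cH_Z\psi(0)=0$. Division by $Z_\al$ then gives a smooth admissible field close to $V$.
\end{rem}

\section{Local existence at the cusp}

Our main result is the following.

\begin{thm}\label{main}
Let $g\ge0$, and assume (I) or (II). There exist $T>0$ and a solution of \eqref{euler}, smooth up to the boundary for $0\le t<T$, with the following properties.
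\begin{enumerate}
\item For every $t<T$ the interface is a smooth graph on which $\sigma>0$. In case (I) its distance to the bottom is bounded below.
\item The functions $Z$ and $V$ extend smoothly to $t=T$, and $\sigma=a|Z_\al|$ with $a$ smooth and strictly positive on $\T\times[0,T]$. The fields $v+(\omega y,0)$ and $\nabla P$ are uniformly bounded.
\item As $t\to T$, the maximum of the curvature is $(C_1+o(1))(T-t)^{-2}$ with $C_1>0$, and $\|\nabla v\|_{L^\infty}$ is comparable to $(T-t)^{-1}$.
\item The function $\eta(\cdot,t)$ converges uniformly to a function that is smooth except at one point $x_*\in\T$, where
$$\eta(x,T)-\eta(x_*,T)=(C_2+o(1))|x-x_*|^{2/3},\qquad C_2>0 .$$
\end{enumerate}
In case (I) one can also require either that the velocity potential be periodic, or that $\eta(\cdot,T)$ be uniformly as close as desired to any given smooth graph above the bottom.
\end{thm}

A \emph{formal solution} is a solution of \eqref{Zeq}--\eqref{Veq} in formal power series in $t$ for which $Z$, $V$, $b$ and
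$$a\equiv A/|Z_\al|^2$$
have smooth coefficients. The coefficients of $R$ and $N$ may have poles at $\al=0$; see Section 4. The operator $S_Z$ acts on formal series by Taylor expansion. Theorem \ref{main} follows from the next two statements.

\begin{thm}\label{formal}
There is a formal solution with $p=s_1=s_2=0$ whose value at $t=0$ is a cusp datum, and which satisfies $a(\cdot,0)>0$ and $\Re V_\al(0,0)>0$. In case (I) one can take either $\Gamma=0$, or the initial curve uniformly close to any given smooth graph above the bottom.
\end{thm}

\begin{thm}\label{exact}
Every such formal solution is the Taylor series of a pair $(Z,V)$, smooth for $0\le t\le T$ with some $T>0$, which has $X_\al>0$ and gives a solution of \eqref{euler} for $0<t\le T$. Moreover $\sigma=a|Z_\al|$, where $a$ is smooth and positive on $\T\times[0,T]$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
The change $(t,v,\omega)\mapsto(T-t,-v,-\omega)$ preserves \eqref{euler}. It therefore suffices to study the solution of Theorem \ref{exact} as $t\downarrow0$.

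Put $\lambda=\Re V_\al(0,0)>0$. By \eqref{lagr} and \eqref{tip}, for some real $\lambda'$,
\begin{equation}\label{open}
Z_\al=\frac{i\al}{2\gamma}+(\lambda+i\lambda')t+O(\al^2+t^2),\qquad X_\al\ge c(t+\al^2)\quad(|\al|\le\pi),
\end{equation}
when $t$ is small. Hence $|Z_\al|$ is comparable to $t+|\al|$, and its minimum is $(\lambda+o(1))t$. The curvature is
$$\frac{\Im(Z_{\al\al}\bar Z_\al)}{|Z_\al|^3}=\frac{\lambda t}{2\gamma|Z_\al|^3}+O(t^{-1}),$$
which gives $C_1=1/(2\gamma\lambda^2)$.

By the minimum principle $\Re Z_w\ge ct$. It follows that $|Z_w|\ge c\min(1,t+|w|)$ for $|\Re w|\le\pi$. The holomorphic extension of $V$ is smooth up to $t=0$, and by Bernoulli's law so is $P\circ Z$. Since $V_\al(0,0)\ne0$, the supremum of $|V_w/Z_w|$ is comparable to $1/t$. The gradient of $P\circ Z$ vanishes at $(w,t)=(0,0)$, so $\nabla P$ is bounded.

Finally, \eqref{tip} shows that at $t=0$ the increments of $X$ and $Y$ near $\al=0$ are asymptotic to positive multiples of $\al^3$ and $\al^2$. This proves item 4.
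\end{proof}

\begin{rem}\label{sharp}
The hypotheses that $B$ is nonconstant in (I) and that $\omega\neq0$ in (II) cannot be dropped. Suppose that $g>0$ and $\omega=0$, with a flat bottom or infinite depth, and that items 1 and 2 hold. At time $T$ the function $P\circ Z$ is superharmonic and vanishes on $\R$. It has positive outer normal derivative on the bottom, or tends to $+\infty$ at infinite depth. Hopf's lemma gives $a|Z_\al|^2=A>0$, so no cusp forms.
\end{rem}

\section{Formal solutions with a remote pressure}

We begin with a cusp datum at whose tip $A$ is \emph{negative}. This is the only place where we use that $B$ is nonconstant or that $\omega\ne0$.

\begin{lem}\label{base}
There is a cusp datum $\sD_*$ with $\Re V_\al(0)>0$ for which the function $A_*$, given by \eqref{Adef} without sources, satisfies $A_*(0)<0$. In case (I) either additional requirement of Theorem \ref{formal} can be met.
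\end{lem}

\begin{proof}
We first find a smooth graph $Z^s$ and an admissible $V$ for which $A$ has negative mean.

In case (I), let $f$ be holomorphic above the bottom and smooth up to it, with $f\,dz$ real along the bottom. Then $V=f\circ Z^s$ is admissible. By \eqref{Adef}, the mean of $A$ is
$$g-\frac1{2\pi}\Im\int_{Z^s}\bar f\,df .$$
Since $f$ can be multiplied by a large constant, it is enough to make the imaginary part of the integral positive.

Let $\Theta$ be the periodic conformal map from the region above the bottom onto the upper half-plane. The choice $f=\Theta'$ works for every graph. Indeed, by Green's formula the quantity in question is $2\iint|\Theta''|^2$ over the region above the graph, and $\Theta''\not\equiv0$.

To have $\Gamma=0$, take $f=\Theta'\cdot(u\circ\Theta)$, where $u$ is a real trigonometric polynomial of mean zero. Along the bottom, $\Im(\bar f\,df)=|f|^2d\arg\Theta'$. Since $\arg\Theta'$ is periodic and nonconstant there, we can choose $u$ so that the integral over the bottom is positive. It remains positive over the graph of $B+\ep$ for small $\ep>0$.

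In case (II), let $Y$ have mean zero and take $V=\frac\omega2\Pi Y$. Using $X_\al=1+|D|Y$, we find that the mean of $A$ is
$$g-\frac{\omega^2}{4\pi}\int_\T Y|D|Y\,d\al .$$
For the graph with $Z^s_\al=(1+ce^{-i\al})/(1-ce^{-i\al})$, $0<c<1$, this equals $g-\omega^2\sum_{j\ge1}c^{2j}/j$. It is negative for $c$ near $1$.

After translating $\al$, we have $A(0)<0$ in both cases. Now insert a small cusp by setting
$$\frac1{Z^\gamma_w}=\gamma\,\frac{1+e^{-iw}}{1-e^{-iw}}+\frac{1-\gamma}{Z^s_w},$$
keeping the mean of $Z-\al$. The real part of the right side is bounded below by a positive constant. Hence the maps $Z^\gamma$ are uniformly Lipschitz and converge uniformly to $Z^s$ as $\gamma\to0$.

In case (I) take $V=f\circ Z^\gamma$. Let $V_+$ be the part of $V$ with strictly positive frequencies. Then \eqref{Adef} gives the following version of Wu's formula:
$$A=g+\frac1{8\pi}\int_\T\frac{|V(\al)-V(\al')|^2}{\sin^2\frac{\al-\al'}2}\,d\al'-2\Re(\bar V|D|V_+)+\Im\pa_\al S_Zh .$$
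The integral converges as $\gamma\to0$ by dominated convergence. The function $V_+$ converges in $C^\infty$, since its Fourier coefficients can be computed on a line inside the fluid. The last term converges by (H1).

In case (II) leave $V$ unchanged as a function of $\al$. The part of $A$ that depends on $Z$ is $\omega\big([|D|,\Re V]Y+Y\Im V_\al\big)$, which converges because $Y$ converges in H\"older norms.

Thus $A(0)<0$ for small $\gamma$. By Remark \ref{jets}, a small perturbation gives $\Re V_\al(0)\ne0$. In case (I) we may choose its sign, because $V_\al(0)=f'Z^\gamma_\al(0)=0$ before the perturbation.

In case (II) we make a further small change before inserting the cusp. Add to $V$ the function $iMj^{-1}e^{-ij\al}$, with $M$ fixed and large. This increases $V_\al(0)$ by $M$. It tends to zero in every H\"older norm of exponent less than $1$ as $j\to\infty$. For the fixed smooth curve $Z^s$, the function $A$ is the sum of $g$, the integral above, and $\omega\big([|D|,\Re V]Y+Y\Im V_\al-\Re V\big)$. Since $\Im V_\al=-|D|\Re V$, the last expression equals
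$$\omega\big([|D|,Y]\Re V-X_\al\Re V\big).$$
Hence $A$ changes by $o(1)$, and we may assume $\Re V_\al(0)>0$ from the start.
\end{proof}

Write $J_Zh=(G_Zh(0),\pa_\al G_Zh(0))\in\R^2$. Fix a nonzero smooth function $e\ge0$ supported in $[1,2]$, and let
$$e_\pm(\al)=e(\pm\al/\ell),\qquad I=\{\ell\le|\al|\le2\ell\}.$$
Near the origin and off the diagonal, the kernel of $-G_Z$ is $\pi^{-1}(\al-\al')^{-2}$ plus a smooth function. So, for the curve $Z_*$ of $\sD_*$, the value and the first two derivatives of $-G_{Z_*}(e_\pm^6)$ at $0$ are
\begin{equation}\label{bump}
c_0\ell^{-1}+O(\ell),\qquad \pm c_1\ell^{-2}+O(\ell),\qquad c_2\ell^{-3}+O(\ell),\qquad c_j>0 .
\end{equation}
For small $\ell$ there are therefore unique numbers $\lambda^*_\pm=\ell|A_*(0)|/(2c_0)+O(\ell^2)>0$ such that
\begin{equation}\label{Atilde}
\tilde A=A_*-G_{Z_*}(\lambda_+^*e_+^6+\lambda_-^*e_-^6)
\end{equation}
satisfies $\tilde A(0)=\tilde A'(0)=0$. Moreover $\tilde A''(0)>0$.

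Define smooth functions $\chi=(\chi_+,\chi_-)$ of the physical variable $x$ by $\chi_\pm(X_*(\al))=e(\pm3\al/\ell)^6$. From now on the pressure has the form
$$p=r(t)\cdot\chi(X),\qquad r(t)\in\R^2 .$$
Let $\cG_0$ be the set of cusp data such that
\begin{itemize}
\item $\Re V_\al(0)>0$;
\item the support of $\chi(X)$ does not meet $I\cup\{0\}$;
\item each of the pairs $J_Z(\chi_\pm(X))$ and $J_Z(e_\pm^6)$ is a basis of $\R^2$.
\end{itemize}
By \eqref{bump} we can fix $\ell$ so small that $\sD_*\in\cG_0$.

To handle the poles, put
$$\cM=\bigcup_m(1-e^{-i\al})^{-m}C^\infty(\T),\qquad \cM_-=\bigcup_m(1-e^{-i\al})^{-m}\cO .$$
Then $\cM=\cM_-\oplus C_+^\infty$, where $C^\infty_+$ consists of the smooth functions with strictly positive frequencies. To decompose an element, subtract from its numerator a polynomial in $e^{-i\al}$ with the same jet at $0$. The sum is direct because the Fourier coefficients of an element of the intersection are both polynomial in the frequency and rapidly decreasing. In a formal solution, holomorphy of $N$ means that its coefficients lie in $\cM_-$.

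\begin{lem}\label{recursion}
Let $\sD\in\cG_0$, and let $s_1,s_2$ be formal series with smooth real coefficients supported in $I$. There is a unique formal series $r(t)$ for which $\sD$ is the initial value of a formal solution, and this solution is unique.

The derivatives of order $j$ of $r,A,a,b$ at $t=0$, and those of order $j+1$ of $Z,V$, depend smoothly on $\sD$ and on the derivatives of order at most $j$ of $s_1,s_2$.
\end{lem}

\begin{proof}
Suppose that $Z,V$ are known to order $j$, with the coefficients of $Z-\al$ in $\cO$, and that $r,a$ are known to order $j-1$.

The function $|Z_\al(\cdot,0)|^2$ has an exact double zero at $0$ and no other zero. So $A=a|Z_\al|^2$ can be solved at order $j$, with a smooth coefficient of $a$, exactly when a certain smooth function has vanishing $1$-jet at $0$. The unknown $\pa_t^jr(0)$ enters that function through $-G_Z(\pa_t^jr(0)\cdot\chi(X))$. It is therefore uniquely determined.

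The coefficients of $R$ lie in $\cM_-$. The decomposition of $\bar WR+is_1$ gives a unique smooth real $b$ to order $j$. Then
$$Z_t=NZ_\al=\bar W+(is_1-b)Z_\al$$
has coefficients in $\cM_-\cap C^\infty=\cO$, with imaginary mean. Finally, the right side of \eqref{Veq2} is smooth, because $AR=a\bar Z_\al$ and $p+s_2$ vanishes near $0$. This gives $Z,V$ to order $j+1$. Every operation used is smooth and loses finitely many derivatives.
\end{proof}

For $s_1=s_2=0$ we write $r_j(\sD)=\pa_t^jr(0)$, and we put
$$\cG=\{\sD\in\cG_0:\ a(\cdot,0)>0\}.$$
This set is open among cusp data for some $C^{m_0}$ norm. To prove Theorem \ref{formal} we must find $\sD\in\cG$ with $r_j(\sD)=0$ for all $j$. The next lemma shows how the sources act on these numbers.

\begin{lem}\label{effect}
Let $n\ge1$, $s_1=O(t^{n-1})$ and $s_2=O(t^n)$. These sources do not change $\pa_t^jr(0)$ for $j<n$. They change $\pa_t^nr(0)$ by the vector $\delta r$ determined by
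$$J_Z\big(\delta r\cdot\chi(X)+A\,\pa_t^{n-1}s_1+\pa_t^ns_2\big)=0\qquad\text{at }t=0 .$$
\end{lem}

\begin{proof}
The derivatives of $Z,V,r,A,a$ of order less than $n$ are unchanged. Hence the change $\delta$ in the derivatives of order $n$ obeys the rules of a first variation. By \eqref{Zeq} and \eqref{Veq},
$$\delta Z=N'Z_\al,\qquad\delta V=N'V_\al,\qquad N'=i\Pi(\pa_t^{n-1}s_1).$$
The function $N'$ is real outside $I$, so $\delta p=\delta r\cdot\chi(X)+p_\al\Re N'$. Also
$$\delta h=\Re\big(N'(\bar WV_\al-i\tg Z_\al)\big)+\delta p+\pa_t^ns_2 .$$
Using \eqref{Adef}, we obtain
$$\delta h+\Re(N'F_\al)=\delta r\cdot\chi(X)+A\,\pa_t^{n-1}s_1+\pa_t^ns_2\equiv H .$$
By (H2), $\delta F=N'F_\al-\cH_ZH$. Near $\al=0$, where $N'$ is real, \eqref{Adef} now gives $\delta A=(N'A)_\al-G_ZH$. Therefore
$$\delta A-a\,\delta|Z_\al|^2=(N'a_\al-N'_\al a)|Z_\al|^2-G_ZH$$
near $0$. The left side equals $|Z_\al|^2\delta a$, so $J_ZH=0$.
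\end{proof}

\section{Replacing the pressure by short waves}

\subsection{Averaging}

Let $k$ be a large integer. We consider smooth profiles $u(\al,\vt)$ on $\T^2$, whose $C^m$ norms grow at most polynomially in $k$, and we evaluate them at $\vt=k\al$. A subscript $\al$ denotes the total derivative. Put $E=e^{-i\vt}$. Write $\langle u\rangle$ for the mean in $\vt$, and $[u]$ for the part of $u$ containing the powers $E^j$, $j\ge1$.

A \emph{wave} is a profile with $u=[u]$ that is supported in $\al\in I$. Each of our profiles is bounded in $C^\infty(\T^2)$ by a single power of $k$. Integration by parts then shows that a wave differs by $O(k^{-\infty})$ in $C^\infty(\T)$ from its projection $u^-$ onto strictly negative frequencies. The holomorphic extension of $u^-$ is $O(k^{-\infty})$ away from $I$.

Let $\sD=(Z,V)\in\cG_0$. Let $\zeta,q$ be waves such that $k\zeta$ and $q$ are bounded profiles and $\Re(Z_\al+\zeta_\al)\ge c>0$ on $I\times\T$. Then
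$$\rho=(Z_\al+\zeta_\al)^{-1}-Z_\al^{-1}$$
is a wave as well, since it is holomorphic in $|E|<1$ and vanishes at $E=0$. Define a new cusp datum $\sD^k$ by
$$U^k=U+\rho^-,\qquad V^k=V+q^-+O(k^{-\infty}).$$
Its curve is $Z^k=Z+\zeta+O(k^{-\infty})$.

The last term in $V^k$ restores admissibility in case (I). Indeed, $(V+q^-)Z^k_w$ is holomorphic in the old fluid region and equals $VZ_w+O(k^{-\infty})$ near its bottom. By elliptic regularity and (H1), it equals $\pa_\al\cH_{Z^k}\psi^k+O(k^{-\infty})$ on $\R$ for some $\psi^k$ with the same $\Gamma$. So Remark \ref{jets} applies.

For large $k$ we have $\sD^k\in\cG_0$. All these constructions are continuous in the data and uniform on compact families.

\begin{lem}\label{average}
Up to errors $O(k^{-\infty})$ in each Taylor coefficient, the formal solution with datum $\sD^k$ and $s_1=s_2=0$ is
$$Z=Z^\flat+\zeta,\qquad R=R^\flat+\rho,\qquad V=V^\flat+q,\qquad r=r^\flat .$$
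Here $\zeta,\rho,q$ are formal series of waves, with $\rho=(Z^\flat_\al+\zeta_\al)^{-1}-R^\flat$. The quantities marked $\flat$ form the formal solution with datum $\sD$ and sources
\begin{equation}\label{sources}
s_1=\Im\langle\bar u\rho\rangle,\qquad s_2=\langle Q\rangle,\qquad\text{where } u=q-\omega\Im\zeta,\quad Q=\tfrac12|q|^2-\omega\Im\zeta\,\Re q .
\end{equation}
With $D_t=\pa_t+b^\flat\pa_\al$ and $\kappa=is_1+[\bar uR-u\bar R]$, the waves satisfy
\begin{equation}\label{waves}
\begin{aligned}
D_t\zeta&=[\kappa Z_\al],\\
D_t\rho&=\big[\kappa R_\al-\kappa_\al R+b^\flat_\al R-\bar W^\flat_\al R^2\big],\\
D_tq&=\Big[\kappa V_\al+i\omega q-R\big(iA^\flat+\pa_\al s_2+\bar W^\flat_\al q-i\tg^\flat_\al\zeta+2\pa_\al[Q]\big)\Big].
\end{aligned}
\end{equation}
If $q=q_1(\al)E$ at $t=0$, then at that time
\begin{equation}\label{static}
A=A^\flat+k|q_1|^2+O(|q_1|+k^{-1}),
\end{equation}
and $A-A^\flat=O(k^{-\infty})$ with all derivatives off the support of the waves.
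\end{lem}

\begin{proof}
The coupled system can be solved recursively. The waves to order $j$ give the sources to order $j$. Lemma \ref{recursion} gives the $\flat$ quantities, and the equations for $\zeta$ and $q$ give the waves to order $j+1$.

We compare this with the recursion for $\sD^k$, by induction on $j$ and modulo $O(k^{-\infty})$. Waves are holomorphic and their conjugates are antiholomorphic. By (H1), neither is seen by $S_Z$. Therefore
\begin{align*}
N&=N^\flat+[\bar WR-W\bar R]=\bar W^\flat R-b^\flat+\kappa,\\
F&=F^\flat-2[h]=F^\flat-\bar W^\flat q+i\tg^\flat\zeta-2[Q].
\end{align*}
We have used that $\Im\langle\bar WR\rangle$ and $\langle h\rangle$ contain exactly the sources \eqref{sources}.

The waves vanish near $\al=0$ and near the support of $\chi(X)$. So the conditions that determine $r$ and $r^\flat$ agree to order $j$. Divisions at $\al=0$ preserve errors $O(k^{-\infty})$, because both initial tangent vectors have an exact simple zero there.

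Each factor on the right of \eqref{Zeq} and \eqref{Veq} contains only nonnegative powers of $E$. For such factors, the mean of a product is the product of the means. Thus the means of these equations are the $\flat$ equations. Their oscillating parts, rewritten with \eqref{Adef} for $A^\flat$, are the first and third equations in \eqref{waves}. This completes the induction. The second equation follows from $R_t=NR_\al-N_\al R$.

Finally, the left sides of \eqref{Adef} for the full and the $\flat$ solutions differ by
$$\bar uV_\al-\bar W^\flat_\al q+i\tg^\flat_\al\zeta-2\pa_\al[Q]+i\omega Z_\al\Re q .$$
For $q=q_1E$ we have $[|q|^2]=0$, and this expression is $-ik|q_1|^2+O(|q_1|+k^{-1})$. This proves \eqref{static}.
\end{proof}

If $\zeta=0$, the construction of $\sD^k$ and the conclusions about $r(0)$ and $A(\cdot,0)$ only require that $q_1$ vanish near $\al=0$. The proof is the same.

\subsection{Adjusting one derivative of the pressure}

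\begin{lem}\label{step}
Let $n\ge1$, and let $(\sD,c)$ range over a compact subset of $\cG\times\R^2$. For large $k$ there are data $\sD^k\in\cG$, continuous in $(\sD,c)$, such that, uniformly as $k\to\infty$,
$$r_j(\sD^k)\to r_j(\sD)\quad(j<n),\qquad r_n(\sD^k)\to c .$$
Moreover $Z^k\to Z$ uniformly, and $\sD^k\to\sD$ in $C^m$ for every integer $0\le m<(n-2)/4$.
\end{lem}

\begin{proof}
\emph{Scaling.} Let $\mu=k^{2/3}$ if $n=1$, and $\mu=k^{1/2}$ if $n\ge2$. Put
$$\ep=k\mu^{-1-n/2},\qquad\beta=k\mu^{-2}.$$
As $k\to\infty$, the pair $(\ep,\beta)$ tends to $(1,0)$ if $n=1$, to $(1,1)$ if $n=2$, and to $(0,1)$ if $n\ge3$. Write
$$\rho=\ep\hr,\qquad q=\mu^{-n/2}\hq,\qquad\zeta=\ep k^{-1}\hat\zeta,\qquad\tau=\mu t .$$
We will choose initial waves $\hr_0,\hq_0$, independent of $k$, with $\Re(R+\ep\hr_0)$ positive and bounded below. We define the initial $\zeta$ by $k\zeta_\vt=(R+\ep\hr_0)^{-1}-Z_\al$. Then $\hr=\hr_0+O(k^{-1})$ at $t=0$.

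In Lemma \ref{average}, replace the phase $k\al$ by $k\theta$, where $D_t\theta=0$ and $\theta(\al,0)=\al$. This is a formal translation in $\vt$, so it commutes with $\langle\cdot\rangle$ and $[\cdot]$. After this change, $D_t$ no longer differentiates in $\vt$.

We claim that at $t=0$ the $\tau$-derivatives of $\hr,\hq,\hat\zeta$ of order at most $n$ are bounded profiles. Suppose that this is known to order $j$. Then
\begin{equation}\label{ssize}
\pa_t^is_1=O(\beta\mu^{i+1-n}),\qquad\pa_t^is_2=O(\mu^{i-n})\qquad(i\le j).
\end{equation}
If $j\le n-1$, Lemma \ref{recursion} bounds the $t$-derivatives of the $\flat$ quantities and of $\theta$ to order $j$. Now $\kappa=O(\mu^{-n/2})$, $k\mu^{-n/2}=\ep\mu$ and $\ep=\beta\mu^{1-n/2}$. So \eqref{waves} gives the claim to order $j+1$.

The same count identifies the limit. Up to $O(\mu^{-1})$, we may freeze the $\flat$ quantities at $t=0$ and drop $\zeta$ from $u$ and $Q$. We may also discard every term in which no derivative falls on the phase, except $-iA^\flat\rho$. Thus the $\tau$-derivatives of order at most $n$ converge to those of the formal solution of
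\begin{equation}\label{cell}
\begin{aligned}
\hr_\tau&=\ep\hat\kappa\hr_\vt-(R+\ep\hr)\hat\kappa_\vt,\\
\hq_\tau&=\ep\hat\kappa\hq_\vt-i\beta A\hr-\ep(R+\ep\hr)[|\hq|^2]_\vt,\\
\hat\kappa&=-\bar R\hq+\ep\big(i\hat s_1+[\bar{\hq}\hr-\hq\bar{\hr}]\big).
\end{aligned}
\end{equation}
Here $\ep,\beta$ take their limiting values, and
$$\hat s_1=\Im\langle\bar{\hq}\hr\rangle,\qquad\hat s_2=\tfrac12\langle|\hq|^2\rangle .$$
The point $\al\in I$ is only a parameter in \eqref{cell}. The coefficients $R$ and $A>0$ are those of $\sD$ at $t=0$.

By \eqref{ssize}, the limiting sources satisfy the hypotheses of Lemma \ref{effect}, and
$$A\,\pa_t^{n-1}s_1+\pa_t^ns_2\longrightarrow L\equiv\big(\beta A\,\pa_\tau^{n-1}\hat s_1+\pa_\tau^n\hat s_2\big)\big|_{\tau=0}.$$
The vectors $J_Z(e_\pm^6)$ form a basis. So it suffices to obtain $L=\lambda e_\pm^6$ on each of the two arcs of $I$, for any $\lambda$ in a bounded interval, with waves that are continuous in $(\sD,\lambda)$. We drop the subscript $\pm$.

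\emph{The case $n=1$.} Take $\hr_0=ic'e^3E$ and $\hq_0=(\lambda/c')^{1/3}eE$, where $c'>0$ is small. At $\tau=0$ the $E$-component of $\hq_\tau$ is $\hat s_1\hq_0$. Hence $L=\hat s_1|\hq_0|^2=\lambda e^6$.

\emph{The case $n=2$, $\lambda\ge0$.} Take $\hq_0=0$. Then $\hq_\tau=-iA\hr_0$ at $\tau=0$, so $L=2A^2\langle|\hr_0|^2\rangle$. Let
$$\hr_0=(\lambda/2)^{1/2}A^{-1}e^3\varrho,\qquad\varrho=c_M\sum_{j=1}^M(1-j/M)E^j,$$
with $c_M>0$ chosen so that $\langle|\varrho|^2\rangle=1$. Positivity of the Fej\'er kernel gives $\Re\varrho\ge-c_M/2$, and $c_M\to0$. Thus $\Re(R+\hr_0)$ stays positive for a fixed large $M$.

\emph{The case $n=2$, $\lambda\le0$.} Take $\hr_0=0$ and $\hq_0=\xi E$, with $\xi(\al)$ real. At $\tau=0$,
$$\hr_\tau=-i|R|^2\xi E,\qquad\hq_\tau=i\bar R\xi^2E^2,\qquad\pa_\tau\hat s_1=-|R|^2\xi^2 .$$
The three terms in the equation for $\hq$ contribute $-|R|^2\xi^3$, $-A|R|^2\xi$ and $-|R|^2\xi^3$ to the coefficient of $E$ in $\hq_{\tau\tau}$. Therefore
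$$\pa_\tau^2\hat s_2=-|R|^2\xi^2(A+\xi^2),\qquad L=-|R|^2\xi^2(2A+\xi^2).$$
We get $L=\lambda e^6$ with the smooth function
$$\xi=|\lambda|^{1/2}e^3|R|^{-1}\Big(A+\sqrt{A^2+|\lambda|e^6|R|^{-2}}\Big)^{-1/2}.$$

\emph{The case $n\ge3$.} Now \eqref{cell} is linear. With $\Omega=|R|\sqrt A$, it has the standing wave solutions
$$\hq=\xi\cos(\Omega\tau+\varphi)E,\qquad\hr=i\hq_\tau/A .$$
For them $\pa_\tau\hat s_2=A\hat s_1$, so
$$L=2\pa_\tau^n\hat s_2=\tfrac12\xi^2(2\Omega)^n\cos(2\varphi+n\pi/2).$$
Take $\xi=(2|\lambda|)^{1/2}(2\Omega)^{-n/2}e^3$, and choose $\varphi$ so that the cosine equals the sign of $\lambda$.

For $n\ge2$ the waves vanish at $\lambda=0$, so the choices for the two signs fit together continuously.

\emph{The sign of $a$.} In every case $\hq_0$ is a multiple of $E$. So \eqref{static} gives $A\ge A^\flat-C/k$ at $t=0$. Also $A^\flat(\cdot,0)$ converges in $C^\infty$ to the corresponding function for $\sD$, because $s_2(\cdot,0)\to0$. Hence $A>0$ outside a small neighborhood of $0$. In that neighborhood $a$ converges uniformly. It follows that $\sD^k\in\cG$ for large $k$.

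The last assertions of the lemma follow from the sizes of $\zeta$, $\rho$ and $q$.
\end{proof}

\subsection{Proof of Theorem \ref{formal}}

Let $\Delta\subset\R^2$ be the closed disc of small radius $d$ centered at the origin. We construct continuous maps $\sD_n:\Delta^{n+1}\to\cG$ such that
\begin{equation}\label{induct}
|r_j(\sD_n(c_0,\dots,c_n))-c_j|<d\qquad\text{for }0\le j\le n .
\end{equation}

\emph{The first step.} Recall $\tilde A$ from \eqref{Atilde}. Choose $\ell'<\ell/6$ so that $\tilde A''>0$ for $|\al|\le2\ell'$. Let $e_0$ be smooth, equal to $0$ for $|\al|\le\ell'$ and to $1$ for $2\ell'\le|\al|\le\pi$. Perturb $\sD_*$ with $\zeta=0$ and $q=q_1E$, where
$$q_1=\sqrt2\,e_0\,(\lambda_0+\lambda_+e_+^6+\lambda_-e_-^6)^{1/2}.$$
Then $s_2=\lambda_0e_0^2+\lambda_+e_+^6+\lambda_-e_-^6$ at $t=0$.

Given $\lambda_0>0$ and $c_0\in\Delta$, choose $\lambda_\pm$ so that
$$A^\flat=A_*-G_{Z_*}\big(s_2+c_0\cdot\chi(X_*)\big)$$
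has vanishing $1$-jet at $0$. In other words, $r^\flat(0)=c_0$. If $\lambda_0$ and $d$ are small, then $\lambda_\pm$ are close to $\lambda_\pm^*>0$, and $A^\flat_{\al\al}>0$ for $|\al|\le2\ell'$.

Now take $k$ large. Then $r_0(\sD^k)=c_0+O(k^{-\infty})$. By \eqref{static} and the statement following it, $a>0$ for $|\al|\le2\ell'$. Elsewhere the term $k|q_1|^2\ge2k\lambda_0$ dominates, so $a>0$ there too. This defines $\sD_0$.

\emph{The induction.} Apply Lemma \ref{step} to the pairs $(\sD_{n-1}(c_0,\dots,c_{n-1}),c_n)$. The inequalities \eqref{induct} are strict on a compact set, so they persist for large $k$. This defines $\sD_n$.

We can choose $k$ so that step $n$ moves the curve by at most $2^{-n}d'$ in the uniform norm, for any prescribed $d'>0$. For large $n$ we also require that it move the data by at most $2^{-n}d''$ in $C^{m_n}$, where $m_0\le m_n\to\infty$. Here $d''>0$ is so small that every admissible datum within $C^{m_0}$ distance $d''$ of the last preceding compact family belongs to $\cG$.

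\emph{The limit.} By \eqref{induct}, the map $c\mapsto\big(c_j-r_j(\sD_n(c))\big)_{j\le n}$ sends $\Delta^{n+1}$ into itself. Brouwer's theorem gives $c^{(n)}$ with $r_j(\sD_n(c^{(n)}))=0$ for all $j\le n$.

The data $\sD_n(c^{(n)})$ are bounded in every $C^m$. A subsequence converges in $C^\infty$ to an admissible datum $\sD$, which lies in $\cG$ by the choice of $d''$. By continuity, $r_j(\sD)=0$ for every $j$. We have not changed $\Gamma$, and the curve has moved by at most $d'$. \qed

\section{From formal to exact solutions}

This section proves Theorem \ref{exact}. We call a smooth function \emph{flat} if it vanishes to infinite order at $t=0$.

\subsection{The approximate solution}

We first check that the formal solution remains admissible. More precisely, there is a formal series $\psi$ such that, with $\Phi=\cH_Z\psi$,
\begin{equation}\label{pot}
\Phi_\al=VZ_\al,\qquad\psi_t-\Re(VZ_t)+\tfrac12|V|^2+\tg Y+\omega\Im\Phi=0 .
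\end{equation}
Equations \eqref{Zeq} and \eqref{Veq} give
\begin{equation}\label{curl}
\pa_t(VZ_\al)=\pa_\al(VZ_t)+i\omega VZ_\al+F_\al .
\end{equation}

In case (II), induction in \eqref{Veq} shows that the coefficients of $V$ belong to $\cM_-\cap C^\infty=\cO$ and have mean zero. This gives the first identity in \eqref{pot}. The real part of \eqref{curl} gives the second, once the mean of $\psi$ is chosen suitably.

In case (I), define $\psi$ by the second identity and its initial value. Suppose that the first identity holds modulo $t^n$, as it does for $n=1$. Consider the formal series of holomorphic functions
$$\Xi=\Phi_t-(Z_t/Z_w)\Phi_w-F .$$
On $\T\setminus\{0\}$ it equals $\Phi_t-VZ_t-F$ modulo $t^n$, which is smooth and has real part zero. Each coefficient of $\Xi$ is a holomorphic function, smooth up to the boundary, divided by a power of $Z_w(\cdot,0)$. For the orders less than $n$ the boundary values are bounded, so these coefficients are smooth up to $w=0$.

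By (H2), the first nonzero coefficient of $\Xi$ is real on the initial bottom. Uniqueness for the problem defining $\cH_Z$ now shows that $\Xi=O(t^n)$. Together with \eqref{curl}, this gives the first identity modulo $t^{n+1}$.

By Borel's lemma, choose smooth $Y^0,\psi^0$ for $0\le t\le t_0$ with the given Taylor series, and put $Z^0=\al+x_0+i\Pi Y^0$. For small $t_0$ this curve satisfies \eqref{open} and stays above the bottom.

Let $\cF$ be the space of real flat functions on $\T\times[0,t_0]$, graded by the $C^m$ norms. It is a tame Fr\'echet space, by \cite[II.1.3]{Ham} and a partition of unity in $t$. If $d_0$ is smooth and $|d_0|\ge ct$, then the derivatives of order $j$ of $1/d_0$ are $O(t^{-j-1})$. Taylor's formula gives
\begin{equation}\label{division}
\|f/d_0\|_{C^m}\le C_m\|f\|_{C^{m+1}}\qquad\text{for flat }f .
\end{equation}
So division of a flat function by $d_0$ plus a small flat function is a smooth tame operation.

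For $(y,\phi)$ near $0$ in $\cF^2$, set $Y=Y^0+y$ and $\psi=\psi^0+\phi$. Then $X_\al\ge ct$. Define
$$V=\frac{\pa_\al\cH_Z\psi}{Z_\al},\qquad v_1-iv_2=V-\omega Y,\qquad b=\frac{v_1-X_t}{X_\al},\qquad a=\frac{g+(\pa_t+b\pa_\al)v_2}{X_\al}.$$
By \eqref{pot} and \eqref{lagr}, each numerator is the denominator times a fixed smooth function, plus a flat function. Hence $V,b,a$ are smooth up to $t=0$ and have the Taylor series of the formal solution.

They are smooth tame functions of $(y,\phi)$. This follows from \eqref{division}; for $S_Z$ we use (H1), the chain rule in $t$, and interpolation. After reducing $t_0$ and the neighborhood of $0$, we have $a\ge c>0$.

\subsection{The linearized equations}

For $t>0$ define $\eta$ and $\Psi$ by $\eta(X,t)=Y$ and $\Psi(X,t)=\psi$. Let $G(\eta)$ be the usual Dirichlet--Neumann operator, so that $X_\al\,(G(\eta)\Psi)\circ X=G_Z\psi$. Consider the following functions of $(x,t)$:
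\begin{align*}
\mathcal E_1&=\eta_t-G(\eta)\Psi-\omega\eta\eta_x,\\
\mathcal E_2&=\Psi_t+g\eta+\frac12\Psi_x^2-\frac{(G(\eta)\Psi+\eta_x\Psi_x)^2}{2(1+\eta_x^2)}-\omega\eta\Psi_x+\omega\Im\Phi .
\end{align*}
In the conformal variable they read
\begin{align*}
\mathcal E_1\circ X&=X_\al^{-1}\big(\Im(Z_t\bar Z_\al)-G_Z\psi-\omega YY_\al\big),\\
\mathcal E_2\circ X-v_2\,\mathcal E_1\circ X&=\psi_t-\Re(VZ_t)+\tfrac12|V|^2+\tg Y+\omega\Im\Phi .
\end{align*}
The equation $\mathcal E_1=0$ is the kinematic condition. By Bernoulli's law, the last line is minus the pressure on the interface. So $\mathcal E_1=\mathcal E_2=0$ gives a solution of \eqref{euler}. By \eqref{lagr} and \eqref{pot}, the functions $\mathcal E_j\circ X$ are flat, and they are smooth tame in $(y,\phi)$.

We want to linearize at fixed $x$. For this purpose define
$$\mathcal P(y,\phi)=(\mathcal E_1\circ X^0,\ \mathcal E_2\circ X^0).$$
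To see that $\mathcal P$ is smooth tame into $\cF^2$, write $X(\al,t)=X^0(\al+\xi(\al,t),t)$. This means
$$\xi=\frac{(X-X^0)(\al,t)}{\int_0^1X^0_\al(\al+s\xi,t)\,ds}.$$
The denominator is at least $ct$. By \eqref{division}, the right side is a flat function of $(\al,\xi,t)$, small in $C^1$ and tame linear in $y$. Inversion of diffeomorphisms near the identity and composition are smooth tame \cite[II.2.3]{Ham}. Therefore $\xi$ is flat and smooth tame in $y$, and the same holds for $\mathcal P=(\mathcal E\circ X)\circ(\mathrm{id}+\xi)^{-1}$.

We linearize as in Lannes \cite{Lannes}. Put $m_2=\delta\Psi-v_2\delta\eta$, which is the trace of the variation of the potential at a fixed point. The shape derivative formula is
$$\delta(G(\eta)\Psi)=G(\eta)m_2-\pa_x\big((v_1+\omega\eta)\delta\eta\big).$$
Similarly, the variation of the trace of $\Im\Phi$ is $\Im\cH_Zm_2+(v_1+\omega\eta)\delta\eta$. Substituting these, we find
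\begin{align*}
\delta\mathcal E_1&=\pa_t\delta\eta+\pa_x(v_1\delta\eta)-G(\eta)m_2,\\
\delta\mathcal E_2-v_2\delta\mathcal E_1&=(\pa_t+v_1\pa_x)m_2+\omega\Im\cH_Zm_2+\big(g+(\pa_t+v_1\pa_x)v_2\big)\delta\eta .
\end{align*}
These identities hold whether or not $(\eta,\Psi)$ is a solution.

Pull them back by $X$, and put $m_1=X_\al\,\delta\eta\circ X=\Im(\delta Z\,\bar Z_\al)$. Inverting the derivative of $\mathcal P$ amounts to solving
\begin{equation}\label{linear}
\begin{aligned}
\pa_tm_1+\pa_\al(bm_1)-G_Zm_2&=f_1,\\
\pa_tm_2+b\,\pa_\al m_2+\omega\Im\cH_Zm_2+am_1&=f_2
\end{aligned}
\end{equation}
in flat functions. The variations are recovered from
$$\delta Z=iZ_\al\,\Pi\big(m_1/|Z_\al|^2\big),\qquad\delta\psi=m_2+\Re(V\delta Z).$$
By \eqref{division}, these changes of unknowns and of right sides are smooth tame isomorphisms of $\cF^2$.

The system \eqref{linear} has no singularity at $t=0$. Let $\Lambda=(1-\pa_\al^2)^{1/4}$ and $\mathbf m=(\sqrt a\,m_1,\Lambda m_2)$. By (H1), the operator $G_Z-\Lambda^2$ has order at most zero. Thus
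$$\pa_t\mathbf m+b\,\pa_\al\mathbf m+\begin{pmatrix}0&-\sqrt a\,\Lambda\\ \Lambda\sqrt a&0\end{pmatrix}\mathbf m=\mathcal R\mathbf m+\mathbf f,$$
where $\mathbf f=(\sqrt a f_1,\Lambda f_2)$ and $\mathcal R$ has order zero.

The matrix operator is skew-adjoint and has order $1/2$. The usual commutator estimates give, for all integers $s\ge2$ and a fixed $s_0$,
$$\frac d{dt}\|\mathbf m\|_{H^s}\le C_s\Big(\|\mathbf m\|_{H^s}+\|(y,\phi)\|_{C^{s+s_0}}\|\mathbf m\|_{H^2}+\|\mathbf f\|_{H^s}\Big).$$
The constants are uniform for $(y,\phi)$ in a fixed neighborhood of $0$.

Galerkin approximation and Gronwall's inequality yield a unique smooth solution with zero initial data, together with tame bounds. Time derivatives are estimated from the equation. The equation also shows that the solution is flat when $f_1,f_2$ are flat. The same estimates for differences give continuity in $(y,\phi)$. A continuous tame family of inverses is smooth tame \cite[II.3.1.1]{Ham}.

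\subsection{Conclusion}

We use the Nash--Moser theorem in the following form \cite[III.1.1.1]{Ham}. Let $\mathcal P$ be a smooth tame map from an open subset of a tame Fr\'echet space into a tame Fr\'echet space. If its derivative is invertible at every point and the family of inverses is smooth tame, then $\mathcal P$ is locally invertible.

Hence the range of our map contains a neighborhood of the flat function $\mathcal P(0)$. We finish with a device that Hamilton used for the Ricci flow \cite{Ham2}. Let $\vartheta_0$ be a smooth function that vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. By flatness,
$$\vartheta_0(t/T)\,\mathcal P(0)\to\mathcal P(0)\quad\text{in }\cF^2\text{ as }T\to0 .$$
For small $T$ we can therefore solve $\mathcal P(y,\phi)=\vartheta_0(t/T)\mathcal P(0)$. This gives an exact solution of \eqref{euler} for $0<t\le T$.

On its interface, $-\nabla P=i\sigma Z_\al/|Z_\al|$. The vertical component of Euler's equation then reads $aX_\al=\sigma X_\al/|Z_\al|$. So $\sigma=a|Z_\al|$, and Theorem \ref{exact} is proved. \qed

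\section{Further research}

The data constructed here satisfy infinitely many conditions, and we make no claim of stability. Those conditions make $Z$ and $V$ smooth up to the singular time, which is more than is needed for a cusp to form. Scaling suggests that all but finitely many of them affect only lower-order terms. It is natural to ask whether the singularity persists on a set of finite codimension.

It also remains to decide whether a smooth two-dimensional irrotational wave can develop a local singularity in infinite depth or over a flat bottom. By Remark \ref{sharp}, such a singularity would need a different mechanism from the one found here.

\end{document}
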